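\documentclass[a4paper,twoside,11pt]{amsart}
\usepackage[headings]{fullpage}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage{hyperref}

\newcommand{\bF}{{\mathbb F}}
\newcommand{\bQ}{{\mathbb Q}}
\newcommand{\bR}{{\mathbb R}}
\newcommand{\bZ}{{\mathbb Z}}
\newcommand{\bE}{{\mathbb E}}
\newcommand{\cA}{{\mathscr A}}
\newcommand{\bb}{{\mathbf b}}
\DeclareMathOperator{\Gal}{Gal}

\newtheorem{thm}{Theorem}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{conj}[thm]{Conjecture}
\newtheorem*{thmMAIN}{Main Result}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\newenvironment{pro}[1][Proof]{\noindent{\it #1:} }{\hfill$\square$\medskip}
\numberwithin{equation}{section}

\begin{document}

\title[Sections of split hyperelliptic curves]{Galois sections of split hyperelliptic curves\\[1ex]
{\small --- The section conjecture over $\bQ$ with density one ---}}
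\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{quotation}
\noindent\small{\bf Abstract} --- For every $g\ge2$ we prove Grothendieck's section conjecture for $100\%$ of the curves $y^2=(x-a_1)\cdots(x-a_{2g+1})$ over $\bQ$. Their only sections are those of the $2g+2$ Weierstrass points. Nothing is assumed about the Mordell--Weil rank or the Tate--Shafarevich group of the Jacobian.
\end{quotation}

\section{Introduction}

\noindent This paper passes from the local to the global section conjecture for almost all members of a family of curves with maximal variation in the hyperelliptic locus. Our tools are Kummer theory in the tower of covers attached to a section, and a sieve.

\subsection{The conjecture}
Curves are smooth, projective and geometrically connected. For a curve $X$ over a field $k$, a \textbf{section} is a continuous splitting of
\[
1\to\pi_1(X_{\bar k})\to\pi_1(X)\to\Gal_k\to1 .
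\]
Each $k$-rational point determines a section up to conjugation by $\pi_1(X_{\bar k})$.

\begin{conj}[Grothendieck \cite{Gr}]\label{conj}
If $X$ has genus $\ge2$ and $k$ is a number field, then $X(k)$ maps bijectively to the set of conjugacy classes of sections.
\end{conj}

\subsection{The local theory}
Over a $p$-adic field, Pop and Stix \cite{PS} showed that every section fixes a valuation of the function field. It remained to show that the valuation comes from a point. This was achieved recently, with the help of resolution of non-singularities \cite{MT} and Koenigsmann's birational theorem \cite{Ko}.

\begin{thm}[\cite{OA} Thm 1.1]\label{thm:local}
The analogue of Conjecture~\ref{conj} holds over every finite extension of $\bQ_p$.
\end{thm}

\subsection{Evidence over number fields}
Theorem~\ref{thm:local} combines with work of Stoll \cite{St} Thm 8.6, Harari--Stix \cite{HS} and Stix \cite{Sx} to give the following criterion.

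\begin{thm}[\cite{OA} \S1.4 and \S8]\label{thm:rankzero}
Conjecture~\ref{conj} holds for $X/k$ if $X$ has a nonconstant $k$-morphism to an abelian variety whose Mordell--Weil group and Tate--Shafarevich group are finite.
\end{thm}

This covers the modular curves $X_0(N)$ and $X_1(N)$ over $\bQ$. Zhou \cite{Zh} has treated the Fermat curves, by mapping suitable \'etale covers to modular curves. For general curves, Betts and Stix \cite{BS} prove that the local points of sections form a finite set at each finite place, provided $k$ has no CM subfield.

There are also statistical results. By Bhargava \cite{Bh}, most hyperelliptic curves of even degree have no locally soluble two-cover, and so have neither points nor sections. By Poonen and Stoll \cite{PoSt}, most hyperelliptic curves of odd degree have only one rational point, but their theorem does not determine the sections. In both cases ``most'' is a proportion that tends to $1$ as the genus tends to infinity.

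\subsection{The main result}
Fix $g\ge2$ and put $n=2g+1$. Let $\cA$ be the set of $a\in\bZ^n$ with distinct coordinates. Densities in $\cA$ are taken with respect to the sets $\cA(H)=\cA\cap[-H,H]^n$. For $a\in\cA$ let $X_a/\bQ$ be the curve of genus $g$ with affine equation
\[
y^2=(x-a_1)(x-a_2)\cdots(x-a_n).
\]
Every hyperelliptic curve over $\bQ$ whose Weierstrass points are all rational has this form. The family dominates the moduli space of hyperelliptic curves, which for $g=2$ is all of $\mathcal M_2$.

\begin{thmMAIN}
Let $g\ge2$. For all $a\in\cA$ outside a set of density zero the following holds.
\begin{enumerate}
\item The curve $X_a$ has exactly $2g+2$ conjugacy classes of sections, namely those of its Weierstrass points. In particular Conjecture~\ref{conj} holds for $X_a$, and $X_a$ has no other rational points.
\item Conjecture~\ref{conj} holds for every curve over $\bQ$ with a nonconstant morphism to $X_a$.
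\end{enumerate}
\end{thmMAIN}

Conjecture~\ref{conj} itself remains open, and Section~\ref{sec:final} says where our method stops.

\subsection{Relation to earlier methods}
We do not study the Jacobian of $X_a$. We show that, for almost all $a$, each section lifts to a finite \'etale cover of $X_a$ which dominates over $\bQ$ the fixed curve
\begin{equation}\label{eq:quartic}
\alpha^4+\beta^4=2 .
\end{equation}
Theorem~\ref{thm:rankzero} then applies to that cover. This last step is of the same kind as in \cite{Zh}.

The idea that hyperelliptic curves have \'etale covers dominating a fixed curve is due to Bogomolov and Tschinkel \cite{BT}, see also Poonen \cite{Po}. Their statement is geometric. Over $\bQ$ a section selects a twist of each cover, and hence a twist of the fixed curve, whose rank is not under control. Our work consists in determining these twists. The first one is given by two-cover descent \cite{BrSt}, and the others lie higher in a tower of $2$-power degree.

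The twists are determined by local solubility at the primes dividing the differences $a_i-a_j$. Counting twists by factoring the discriminant goes back to Heath-Brown \cite{HB}, and to Yu \cite{Yu} for elliptic curves with rational $2$-torsion. Sieving for local solubility goes back to Serre \cite{Se}, see also \cite{LS}. For Selmer groups of abelian varieties the local conditions balance the number of candidates. We choose the covers so that the conditions outnumber the candidates, and then an upper bound sieve suffices.

\subsection{Outline of the paper}
Section~\ref{sec:field} attaches to a section a field $M$ and Kummer classes in $\bQ^\times$. Section~\ref{sec:sieve} contains the sieve. In Section~\ref{sec:weier} we attach a Weierstrass point to each section. In Section~\ref{sec:cross} we use it to construct a cross ratio $\lambda\in M$, and show that $\lambda$ is a fourth power. Section~\ref{sec:proof} leads from there to the curve \eqref{eq:quartic}. An estimate for divisor sums is proved in Appendix~\ref{app}.

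\medskip
\noindent{\bf Notation.} An \textbf{edge} is a two-element subset $e=ij$ of $\{1,\dots,n\}$. Two edges are \textbf{adjacent} if they share exactly one element. We put $\ell_{ij}(a)=a_i-a_j$ for $i<j$, and $D(a)=\prod_e\ell_e(a)$. For $a\in\bZ_p^n$ the prime $p$ is \textbf{good} if $p\nmid D(a)$, and it \textbf{lies on} $e$ if $v_p(\ell_e(a))=v_p(D(a))=1$. Standard basis vectors are denoted by $\bb$ with a subscript.

\section{The field of a section}\label{sec:field}

Let $X/\bQ$ be a curve of genus $\ge2$ with function field $K$, and let $s$ be a section. We write $\pi_1(X)=\Gal(\tilde K/K)$ and put
\[
M=\tilde K^{s(\Gal_\bQ)} .
\]
Then $M$ is the union of the function fields of the \textbf{neighbourhoods} of $s$, the finite \'etale covers $X'\to X$ given by open subgroups containing $s(\Gal_\bQ)$. These are curves over $\bQ$, and $s$ is a section for each of them. A \textbf{place} of $M$ is a nontrivial valuation that is trivial on $\bQ$. Since $M/K$ is unramified, places are discrete, and we normalise their value group to be $\bZ$.

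\subsection{Kummer classes}
\begin{lem}\label{lem:kummer}
Let $\nu\ge1$, and let $\varphi\in M^\times$ have value divisible by $\nu$ at every place. Then there is a unique class $[\varphi]_\nu\in\bQ^\times/\bQ^{\times\nu}$ with $\varphi\in[\varphi]_\nu\cdot M^{\times\nu}$.
\end{lem}
\begin{pro}
A $\nu$-th root of $\varphi$ generates an unramified extension, so it lies in $\tilde K$. Hence the Kummer class of $\varphi$ comes from $H^1(\Gal(\tilde K/M),\mu_\nu)=H^1(\Gal_\bQ,\mu_\nu)=\bQ^\times/\bQ^{\times\nu}$.
\end{pro}

\subsection{Specialisation at a prime}\label{sec:special}
By Theorem~\ref{thm:local} every neighbourhood has a $\bQ_p$-point, and hence infinitely many. So finitely many elements of $M^\times$ can be evaluated at a $\bQ_p$-point where none of them has a zero or a pole. Polynomial relations over $\bQ$ are preserved. In particular the value of $\varphi$ represents the image of $[\varphi]_\nu$ in $\bQ_p^\times/\bQ_p^{\times\nu}$. When we argue at a prime $p$, we replace the elements of $M$ in question by such values, without changing notation.

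\subsection{A criterion}
\begin{prop}\label{prop:criterion}
If $M$ contains nonconstant elements $\alpha,\beta$ with $\alpha^4+\beta^4=2$, then $s$ comes from a rational point. The only rational solutions of this equation are $(\pm1,\pm1)$.
\end{prop}
\begin{pro}
The elements $u=\alpha\beta$ and $v=(\alpha^4-\beta^4)/2$ satisfy $v^2=1-u^4$, and $v=\alpha^4-1$ is nonconstant. So a neighbourhood of $s$ dominates the elliptic curve $v^2=1-u^4$, which is $X_0(32)$. By Fermat, the rational points of this curve have $uv=0$. It has complex multiplication and its $L$-function does not vanish at $1$, so its Tate--Shafarevich group is finite by \cite{Ru}. Now apply Theorem~\ref{thm:rankzero} to the neighbourhood. For a rational solution we have $u\ne0$, hence $v=0$.
\end{pro}

\section{Sieving for locally soluble classes}\label{sec:sieve}

Let $P\ge2$. We call $a\in\cA$ \textbf{$P$-regular} if every prime $p>P$ is good or lies on an edge. The number of $a\in\cA(H)$ with $p^2\mid D(a)$ is $O(H^n/p^2)$. So the $a$ that are not $P$-regular have upper density $O(1/P)$.

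\subsection{Testing monomials}
A \textbf{monomial} is a function $\kappa\prod_f\ell_f^{n_f}$ with $\kappa\in\bQ^\times$ and $n_f\in\bZ$. On the hyperplane $a_i=a_j$ the forms $\ell_{ik}$ and $\ell_{jk}$ agree up to sign, and no other two of the forms $\ell_f$ with $f\neq ij$ become proportional.

\begin{lem}\label{lem:test}
Let $\nu\in\{2,4\}$, let $\Phi$ be a monomial not involving $\ell_e$, and let $\Phi_e$ be its restriction to the hyperplane $\ell_e=0$.
\begin{enumerate}
\item Suppose that $\Phi_e$ is not a constant times a $\nu$-th power, and let $\chi$ be a character of $\bF_p^\times$ of order $\nu$. Then $\chi(\Phi_e)$ has mean $O(p^{-1/2})$ on the $\bF_p$-points of the hyperplane at which no other $\ell_f$ vanishes.
\item Suppose that $\Phi_e$ is not a $\nu$-th power in the function field of the hyperplane over $\bQ$. Then the set of $a\in\cA$ such that $\Phi(a)$ is a $\nu$-th power modulo every $p>P$ lying on $e$ has density zero.
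\end{enumerate}
\end{lem}
\begin{pro}
(1) Some linear form occurs in $\Phi_e$ with an exponent not divisible by $\nu$. Sum over a coordinate that occurs in this form, and use Weil's bound.

(2) We claim that for a set of primes $p$ of positive density, $\Phi_e$ fails to be a $\nu$-th power at a third or more of these $\bF_p$-points. In the situation of (1) this holds for all large $p\equiv1\pmod 4$. Otherwise $\Phi_e$ is $\kappa'$ times a $\nu$-th power, with $\kappa'\notin\bQ^{\times\nu}$. If $\kappa'$ is not a square, take the primes modulo which it is a non-residue. If $\nu=4$ and $\kappa'=b^2$, then $\pm b$ are not squares, and we take the $p\equiv1\pmod4$ modulo which $b$ is a non-residue.

Each such prime excludes a proportion $\gg1/p$ of the classes of $a$ modulo $p^2$. As $\sum1/p$ diverges, the Chinese remainder theorem finishes the proof.
\end{pro}

\subsection{Descent data}
Let $\Lambda$ be a finite abelian group killed by $4$. We write $\bQ^\times\otimes\Lambda$ multiplicatively, with $b^c$ for $b\otimes c$. For odd $p$ the valuation $v_p:\bQ_p^\times\otimes\Lambda\to\Lambda$ has kernel $\bF_p^\times\otimes\Lambda$. The classes in $\bQ^\times\otimes\Lambda$ with $v_p=0$ for all $p>P$ form a finite group $\Lambda_P$.

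\begin{defi}
A \textbf{descent datum} consists of $\Lambda$, a nonempty set $C_e\subseteq\Lambda$ of \textbf{colours} for each edge $e$, and subsets
\[
\Omega_{e,c}(p,a)\subseteq\bF_p^\times\otimes\Lambda .
\]
These are given for $c\in C_e$, for $p>P$, and for those $a\in\bZ_p^n$ for which $p$ lies on $e$. They depend on $a$ only modulo $p^2$.

Let $a$ be $P$-regular. A class $\xi\in\bQ^\times\otimes\Lambda$ is \textbf{admissible} for $a$ if for all $p>P$:
\begin{itemize}
\item if $p$ is good, then $v_p(\xi)=0$;
\item if $p$ lies on $e$, then $c=v_p(\xi)$ belongs to $C_e$ and $\xi\cdot\ell_e(a)^{-c}\in\Omega_{e,c}(p,a)$.
\end{itemize}
We call $v_p(\xi)$ the colour of $p$.
\end{defi}

A \textbf{selection} is a family $A$ of nonempty sets $A_e\subseteq C_e$, not all singletons. The edges with $\#A_e>1$ are called \textbf{mixed}. Let $V_e\subseteq\Lambda$ be generated by the differences of elements of $A_e$, and put $V=\sum_eV_e\ne0$. Let $U$ be the image of $\bF_p^\times\otimes V$ in $\bF_p^\times\otimes\Lambda$. We define
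\begin{equation}\label{eq:mass}
m_e(A,p)=\bE_a\ \max_Z\ \sum_{c\in A_e}\frac{\#(\Omega_{e,c}(p,a)\cap Z)}{\#U}.
\end{equation}
Here $Z$ runs over the cosets of $U$, and $\bE_a$ is the mean over the $a\in\bZ_p^n$ for which $p$ lies on $e$.

\begin{defi}
The edge $e$ has \textbf{mass} at most $m$ for the selection $A$ if there are numbers $m_1,m_3,m_5,m_7$ with mean at most $m$ such that $m_e(A,p)\le m_i+O(p^{-1/2})$ for $p\equiv i\pmod8$. The datum is \textbf{subcritical} if for every selection the masses of the edges have upper bounds whose sum is less than the number $\binom n2$ of edges.
\end{defi}

An edge that is not mixed has mass at most $1$. In the applications, an edge that we do not mention has $C_e=\{0\}$ and no further condition. If $2\Lambda=0$, then $U\cong V$. If moreover $\Omega_{e,c}$ prescribes the values of linear forms on $\Lambda$ that have rank $\varrho$ on $V$, then $c$ contributes at most $2^{-\varrho}$ to \eqref{eq:mass}.

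\begin{thm}\label{thm:sieve}
Fix a subcritical descent datum and $\epsilon>0$. There is $P'\ge P$ with the following property. For all $P$-regular $a$ outside a set of upper density at most $\epsilon$, and for every $\xi$ admissible for $a$, any two primes $>P'$ on the same edge have the same colour.
\end{thm}

\subsection{Proof of Theorem~\ref{thm:sieve}}
Implied constants may depend on $n$, $P$ and the datum, but not on $H$ or $P'$. We use Brun's truncation in the following form. For finitely many numbers $x_p\in[0,1]$ indexed by primes, and $J\ge0$,
\begin{equation}\label{eq:brun}
\Big|\prod_px_p-\sum_{\omega(q)\le J}\mu(q)\prod_{p\mid q}(1-x_p)\Big|\le2^{-J}\prod_p\big(1+2(1-x_p)\big).
\end{equation}
Here $q$ runs over the squarefree products of these primes. To see this, multiply each omitted term by $2^{\omega(q)-J}$.

\subsubsection{The sum to be estimated}
Let $\xi$ be admissible for $a\in\cA(H)$. Let $y_{e,c}$ be the product of the primes $p>P$ on $e$ of colour $c$, and choose $c_e\in C_e$ with $y_{e,c_e}$ maximal. Then
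\begin{equation}\label{eq:xi}
\xi=\kappa\prod_e\Big(\ell_e(a)^{c_e}\prod_{c\ne c_e}y_{e,c}^{\,c-c_e}\Big),\qquad\kappa\in\Lambda_P .
\end{equation}
There are finitely many choices for $\kappa$ and $(c_e)$, and we fix one. We list the variables $y_{e,c}$ with $c\ne c_e$ as $y=(y_1,\dots,y_m)$, and may assume $m\ge1$. Put $\Pi(y)=y_1\cdots y_m$ and $k=\#\Lambda$. We have
\begin{equation}\label{eq:div}
\prod_{c\ne c_e}y_{e,c}\ \Big|\ \ell_e(a)\qquad\text{for all }e,
\end{equation}
and each of these products is at most $(2H)^{1-1/k}$. If the conclusion of the theorem fails for $\xi$, then some $y_j$ exceeds $P'$.

We define $f_p(a,y)\in\{0,1\}$ for $(a,y)\in\bZ_p^n\times\bZ_p^m$. For $p\le P$, put $f_p=1$ exactly if $p\nmid\Pi(y)$. For $p>P$, put $f_p=1$ exactly if $p^2\nmid D(a)$, condition \eqref{eq:div} holds in $\bZ_p$, and the class \eqref{eq:xi} satisfies the condition for admissibility at $p$. Then $f_p$ depends only on $(a,y)$ modulo $p^2$, and $f_p=1$ if $p\nmid D(a)\Pi(y)$.

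Put $z=H^{1/(\log\log H)^3}$. For $Y=(Y_1,\dots,Y_m)$ let
\[
S(Y)=\sum_{a\in\cA(H)}\ \sum_{\substack{Y_j\le y_j<2Y_j\\ \eqref{eq:div}\text{ holds}}}\ \prod_{p\le z}f_p(a,y).
\]
We must bound $\sum_YS(Y)$. Here the $Y_j$ are powers of $2$, their product along each edge is at most $(2H)^{1-1/k}$, and the largest exceeds $P'/2$. There are $O((\log H)^m)$ such $Y$. So an error in $S(Y)$ is \textbf{negligible} if it is $O(H^n(\log H)^{-m-1})$.

Let $S^\flat(Y)$ be obtained by truncating the product over $p$ as in \eqref{eq:brun}, with $J=(\log\log H)^2$. All $q$ that occur satisfy $q\le z^J=H^{o(1)}$. With $\mathrm d$ the divisor function, H\"older's inequality gives
\[
|S(Y)-S^\flat(Y)|\le2^{-J}\sum_{a\in\cA(H)}\prod_e\mathrm d(|\ell_e(a)|)^{k+2}\ll2^{-J}H^n(\log H)^{O(1)},
\]
which is negligible.

\subsubsection{Making the divisors small}
Put $\eta=1/(4km)$ and $Y_j'=\min(Y_j,H^\eta)$. We claim that $S^\flat(Y)-S^\flat(Y')$ is negligible. It suffices to change one $Y_j>H^\eta$ at a time. Say that $y_j$ belongs to the edge $12$.

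Fix $q$ and the classes of all $a_i$ and all $y_i$ modulo $q^2$. There are $H^{o(1)}$ choices, and each fixes the weight $\prod_{p\mid q}(1-f_p)$. What remains is a sum
\[
\sum_a\prod_e\phi_e(\ell_e(a)),
\]
where each $a_i$ runs through a residue class in $[-H,H]$. For $0<|t|\le2H$, the number $\phi_e(t)$ counts the tuples $(y_{e,c})_{c\ne c_e}$ in the given intervals and classes whose product divides $t$. For other $t$ it is $0$. Thus $\phi_e\le H^{o(1)}$.

Changing $Y_j$ alters only $\phi_{12}$, say by a function $\psi$. Fix the other variables on the edge $12$, with product $h$. Then $N=2H/h$ satisfies $H^\eta\le Y'_j\le Y_j\le N/H^\eta$ for large $H$. We apply Lemma~\ref{lem:scale} to the positive and to the negative multiples $t$ of $h$. The sum of $1/h$ over the fixed variables is $O(1)$, so
\[
\sup_{\vartheta\in\bR}\Big|\sum_t\psi(t)e^{2\pi i\vartheta t}\Big|\ll H^{1-\eta/2}\log H .
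\]
Now we use that no other edge contains both $1$ and $2$, as in the counting lemma for quasi-random graphs \cite{CGW}. For fixed $a_3,\dots,a_n$, the change in the sum has the form
\[
\sum_{a_1,a_2}\psi_1(a_1)\psi_2(a_2)\psi(a_1-a_2),
\]
with $\psi_1,\psi_2$ supported in $[-H,H]$ and bounded by $H^{o(1)}$. By Parseval this is at most $H^{2-\eta/2+o(1)}$ in absolute value. The claim follows.

\subsubsection{Summing over $a$}
For fixed $y$ and $q$, the summand of $S^\flat(Y')$ is periodic in $a$ with period $q^2\Pi(y)\le H^{1/3}$. There are at most $H^{1/3}$ pairs $(y,q)$. So, with an error $O(H^{n-1/3})$, we may replace the sum over $\cA(H)$ by $(2H)^n$ times the integral over $\hat\bZ^n$.

On $\hat\bZ^n$, consider the number of $y$ in our box that satisfy \eqref{eq:div}, multiplied by $3^{\#\{p\le z\,:\,p\mid D(a)\}}$. It involves only primes up to $H$, and an Euler product bounds its mean square by $(\log H)^{O(1)}$. Hence undoing the truncation by \eqref{eq:brun} costs a negligible error. We may also omit all $y$ such that $p^2\mid\Pi(y)$ for some $p>z$. Indeed such $y$ occur only when $p^2\mid D(a)$ for some $p>z$. This event has measure $O(1/z)$, and Cauchy--Schwarz applies.

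Let $g_p(y)$ be the probability that $f_p(a,y)=1$, for $a\in\bZ_p^n$ conditioned on \eqref{eq:div}. It depends only on $y$ modulo $p^2$, and it is $0$ if $p^2\mid\Pi(y)$. For squarefree $\Pi(y)$ the condition \eqref{eq:div} has measure $1/\Pi(y)$. So, up to a negligible error,
\begin{equation}\label{eq:model}
S(Y)\ll H^n\ \bE_y\prod_{P<p\le z}g_p(y),
\end{equation}
where $\bE_y$ is the mean over the integers $Y_j'\le y_j<2Y_j'$.

\subsubsection{The local factors}
Order the variables so that $Y_1\ge\dots\ge Y_m$. Let $g_p^{(j)}$ be the mean of $g_p$ over $y_1,\dots,y_j\in\bZ_p$. We have $1-g_p^{(j)}(y)\ll1/p$ unless $p$ divides $y_{j+1}\cdots y_m$.

Let $j\ge1$, and suppose that $y_{j+1},\dots,y_m$ are units at $p$. Define a selection $A$ by letting $A_e$ consist of $c_e$ and of those $c$ for which $y_{e,c}$ is among $y_1,\dots,y_j$. Then $\sum_e\#A_e=\binom n2+j$.

Choose $y_1,\dots,y_j\in\bZ_p$ at random, and then $a$ at random subject to \eqref{eq:div}. For each $c\in A_e$, the event that $p$ lies on $e$ and has colour $c$ has probability $1/p+O(1/p^2)$. Outside these disjoint events, $f_p=0$ has probability $O(1/p^2)$. Conditioned on one of them, $a$ is uniformly distributed among the points for which $p$ lies on $e$. The unit parts of $y_1,\dots,y_j$ are uniform and independent of $a$. So for given $a$, formula \eqref{eq:xi} shows that $\xi\,\ell_e(a)^{-c}$ is uniformly distributed on a coset of $U$, and that this coset does not depend on $c$. Therefore
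\begin{equation}\label{eq:localfactor}
g_p^{(j)}(y)\le1-\frac1p\Big(j+\binom n2-\sum_em_e(A,p)\Big)+O(p^{-2}).
\end{equation}
Since the datum is subcritical, there is $c_0>0$ such that for every selection the masses add up to at most $\binom n2-c_0$.

\subsubsection{Summing over $y$}
Put $L_j=1+\log Y_j$ and $T=\log L_1$, and let $L_{m+1}=Y'_{m+1}=1$. We may assume that $P'$, and hence $T$, is large. Put
\[
z_j=\min\big(z,(Y_j')^{1/T^3}\big),\qquad G_j=\prod_{P<p\le z_j}g_p^{(j-1)},\qquad G_{m+1}=1 .
\]
We have $1+\log z_j\gg L_j/T^3$. If $z_j=z$ this holds because then $Y_1\ge z$ and so $T\gg\log\log H$. The mean in \eqref{eq:model} is at most $\bE_yG_1$. We claim that
\begin{equation}\label{eq:step}
\bE_yG_j=\bE_y\prod_{P<p\le z_j}g_p^{(j)}+O(L_1^{-m-1}).
\end{equation}
This is clear if the products are empty, so we may assume $Y_j'\ge2^{T^3}$. Truncate both products by \eqref{eq:brun} with $J=T^2$. The errors are
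\[
\ll2^{-T^2}L_1^{O(1)}\ \bE_y3^{\omega(\Pi(y))}\ll2^{-T^2}e^{O(T)} .
\]
In the term indexed by $q$, the mean over the interval of $y_j$ differs from the mean over $y_j$ modulo $q^2$ by $O(q^2/Y_j')$. By the Chinese remainder theorem the latter mean is the corresponding term on the right of \eqref{eq:step}. As $q\le(Y_j')^{1/T}$, these differences add up to $O((Y_j')^{-1/2})$. This proves \eqref{eq:step}.

On the right of \eqref{eq:step}, the primes up to $z_{j+1}$ give $G_{j+1}$. The primes $p>2Y'_{j+1}$ do not divide $y_{j+1}\cdots y_m$, so \eqref{eq:localfactor} applies to them. By Mertens' theorem for the classes modulo $8$ they contribute $O\big(T^{O(1)}(L_j/L_{j+1})^{-j-c_0}\big)$. The other factors are at most $1$. By induction on $j$,
\[
\bE_yG_1\ll T^{O(1)}\prod_{j=1}^m\Big(\frac{L_j}{L_{j+1}}\Big)^{-j-c_0}+L_1^{-m-1}=\frac{T^{O(1)}}{L_1^{c_0}\,L_1L_2\cdots L_m}+L_1^{-m-1}.
\]
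The sum of this over $Y_2,\dots,Y_m\le Y_1$ is $O(T^{O(1)}L_1^{-1-c_0}+L_1^{-2})$. That is summable over the powers of two $Y_1$, so its sum over $Y_1>P'/2$ tends to $0$ as $P'\to\infty$. Theorem~\ref{thm:sieve} follows. \hfill$\square$

\subsection{How the sieve will be used}\label{sec:discard}
The rest of the proof consists of finitely many steps. In each we may enlarge $P$ and remove from $\cA$ a set of arbitrarily small upper density, where neither depends on the section. We call this \textbf{discarding}. A statement about $X_a$ that holds after discarding holds outside a set of density zero. We always discard so that $a$ is $P$-regular and every edge carries a prime $>P$.

For a subcritical datum, Theorem~\ref{thm:sieve} says that after discarding every admissible class is \textbf{uniform}: all primes $p>P$ on $e$ have one colour $c_e$, and
\[
\xi=\kappa\prod_e\ell_e(a)^{c_e},\qquad\kappa\in\Lambda_P .
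\]
There are only finitely many such expressions. Suppose that admissibility forces a monomial attached to one of them to be a $\nu$-th power modulo all $p>P$ on $e$. By Lemma~\ref{lem:test}~(2), after discarding we may assume that it is a $\nu$-th power on the hyperplane $\ell_e=0$. We call this \textbf{testing on $e$}.

\section{Detecting a Weierstrass point from a section}\label{sec:weier}

From now on $s$ is a section of $X_a$ with field $M$. The divisor of $x-a_i$ is even, so we have classes $\delta_i=[x-a_i]_2$. Their product is trivial.

\begin{prop}\label{prop:weier}
After discarding, every section satisfies one of the following.
\begin{enumerate}
\item[$(\infty)$] All $\delta_i$ are trivial.
\item[$(r)$] There is an index $r$ such that $\delta_k=a_r-a_k$ for $k\ne r$, and $\delta_r=\prod_{k\ne r}(a_r-a_k)$.
\end{enumerate}
\end{prop}
\begin{pro}
We regard $(\delta_i)$ as an element of $\bQ^\times\otimes\bF_2^n$.

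\emph{Local conditions.} Let $p>P$. If $v_p(x)<0$, then all $\delta_i$ agree at $p$, and they are squares at $p$ because $n$ is odd. Now let $x\in\bZ_p$. If at most one $x-a_k$ is a non-unit, then all $v_p(\delta_k)$ are even. Otherwise $p$ lies on an edge $ij$ and $x\equiv a_i\equiv a_j$. Then $v_p(x-a_i)$ and $v_p(x-a_j)$ have minimum $1$ and even sum, so both are odd. Hence $(\delta_i)$ is admissible for the datum with the following two colours on $ij$:
\begin{itemize}
\item colour $0$, with the condition $\delta_i=\delta_j$ at $p$;
\item colour $\bb_i+\bb_j$, with the conditions $\delta_k=a_i-a_k$ at $p$ for all $k\ne i,j$.
\end{itemize}

\emph{Masses.} Fix a selection. If $ij$ is adjacent to a mixed edge $ik$, then $\bb_i+\bb_k\in V$, and each colour contributes at most $1/2$ to the mass of $ij$. If all edges are mixed, then the second colour contributes at most $1/4$, and all masses are at most $3/4$.

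Otherwise let $b\ge1$ be the number of unmixed edges adjacent to a mixed one, and let $b'$ be the number of mixed edges adjacent to no mixed one. The total mass is at most $\binom n2+b'-b/2$. Each edge counted by $b'$ is adjacent to $2(n-2)\ge6$ edges counted by $b$. Each edge counted by $b$ is adjacent to at most two counted by $b'$. So $b\ge3b'$, and the datum is subcritical.

\emph{Uniform classes.} After discarding, $(\delta_i)$ is uniform. Let $\Gamma$ be the graph of the edges of nonzero colour. Then $\delta_k=\kappa_k\prod_{kl\in\Gamma}(a_l-a_k)$ with constants $\kappa_k$. If $\Gamma$ is empty, testing shows that all $\kappa_k$ agree modulo squares. As $n$ is odd, we are in case $(\infty)$.

Let $ij\in\Gamma$. Testing on $ij$ shows that $\delta_k\cdot(a_i-a_k)$ is a square on $a_i=a_j$ for every $k\ne i,j$. So in $\Gamma$ each such $k$ has exactly one neighbour, which is $i$ or $j$. Say that some $k$ is joined to $i$. The same statement for the edge $ik$ now shows that $\Gamma$ consists of all edges through $r=i$. Finally, testing on an edge $rl$ with $l\ne k$ shows that $\kappa_k$ is a square for every $k\ne r$. This is case $(r)$.
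\end{pro}

\section{A cross ratio that is a fourth power}\label{sec:cross}

\subsection{Four square roots}
Put $I=\{1,2,3,4\}$. In case $(r)$ we permute the coordinates so that $r\notin I$. By Proposition~\ref{prop:weier} there are $u_i\in M$, for $i\in I$, as in the following table. It also defines $\zeta\in M$, monomials $\delta$ and $\Delta_{ij}$, and a Weierstrass point $R$.
\[
\renewcommand{\arraystretch}{2}
\begin{array}{c|c|c|c|c|c}
 & u_i^2 & \zeta & \delta & \Delta_{ij} & R\\ \hline
(\infty) & x-a_i & 1 & 1 & a_j-a_i & \infty\\
(r) & \dfrac{x-a_i}{a_r-a_i} & x-a_r & \prod_{k\ne r}(a_r-a_k) & \dfrac{a_i-a_j}{(a_r-a_i)(a_r-a_j)} & (a_r,0)
\end{array}
\]
In both cases
\begin{equation}\label{eq:u}
u_i^2-u_j^2=\Delta_{ij}\,\zeta,\qquad[\zeta]_2=\delta .
\end{equation}
The six edges inside $I$ are called \textbf{inner}. In case $(r)$ the edge $rk$ is called \textbf{radial} if $k\in I$, and \textbf{outer} otherwise. In case $(\infty)$ there are no radial or outer edges. A \textbf{cut} of a set is the set of pairs separated by a partition into two parts, one of which may be empty. We identify cuts with vectors over $\bF_2$.

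\subsubsection{A valuation computation}\label{sec:val}
Let $v$ be a place of $M$, or let $v=v_p$ for a prime $p>P$ that does not lie on a radial edge. All $\Delta_{ij}$ are units, except that $v(\Delta_{ij})=1$ if $p$ lies on the inner edge $ij$. Scale the $u_i$ by a common factor, and $\zeta$ by its square, so that $\min v(u_i)=0$. Then $h=v(\zeta)\ge0$, and $h$ is odd exactly if $p$ lies on an outer edge.

By \eqref{eq:u}, if $h>0$ then all $u_i$ are units, congruent up to sign, and the pairs with $u_i\equiv-u_j$ form a cut of $I$. If $h=0$, then $u_i\equiv\pm u_j$ occurs exactly when $v(\Delta_{ij})=1$, and then $u_i,u_j$ are units. In all cases
\begin{equation}\label{eq:vsum}
v(u_i+u_j)=\begin{cases}h+v(\Delta_{ij})&\text{if }u_i\equiv-u_j,\\ 0&\text{otherwise.}\end{cases}
\end{equation}

\subsection{Choosing the signs}
By \eqref{eq:vsum}, the ratios of the six elements $u_i+u_j$ have even value at every place. Their Kummer classes define
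\[
\xi=(\xi_{ij})\in\bQ^\times\otimes\Lambda,\qquad\Lambda=\bF_2^6/\langle(1,\dots,1)\rangle,
\]
with coordinates indexed by the inner edges.

\begin{prop}\label{prop:signs}
After discarding, the signs of the $u_i$ can be chosen so that $v_p(\xi)=0$ for all $p>P$.
\end{prop}
\begin{pro}
\emph{Local conditions.} By \eqref{eq:vsum} we have $v_p(\xi)=0$ unless $p$ lies on an inner, outer or radial edge.

Let $p$ lie on the inner edge $ij$. Its colour is $0$ if $u_i\equiv u_j$, and $\bb_{ij}$ if $u_i\equiv-u_j$. Let $k\in I\setminus\{i,j\}$. If $u_i\equiv u_j$, then
\[
\frac{u_i+u_k}{u_j+u_k}=\frac{\Delta_{ik}}{\Delta_{jk}}\cdot\frac{u_j-u_k}{u_i-u_k}\equiv1\pmod p .
\]
To see this, use the left side if $u_k\not\equiv-u_i$, and the middle expression otherwise. If $u_i\equiv-u_j$, we apply this with $-u_j$ for $u_j$, and use $u_k-u_j=\Delta_{kj}\zeta/(u_j+u_k)$. So for both $k$ we have at $p$
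\begin{equation}\label{eq:inner}
\xi_{ik}/\xi_{jk}=\begin{cases}1&\text{for colour }0,\\ \Delta_{kj}\,\delta&\text{for colour }\bb_{ij}.\end{cases}
\end{equation}

Let $p$ lie on an outer edge. Then $h$ is odd, and the colour is the cut of $I$ given by the signs $\varepsilon_i\equiv u_i/u_1$. The eight cuts are distinct in $\Lambda$. Up to a common factor, $\xi_{ij}$ equals $\varepsilon_i\Delta_{ij}\delta$ at $p$ if $ij$ is in the cut, and $\varepsilon_i$ if not. So the colour and $a$ determine $\xi$ at $p$, and each $\Omega_{e,c}$ is a single element.

Let $p$ lie on the radial edge $ri$. Here we do not rescale. The number $h=v_p(x-a_r)$ is odd, and it is positive by the proof of Proposition~\ref{prop:weier}. So $u_j\equiv\pm1$ for $j\in I\setminus\{i\}$, and $v_p(u_i^2-u_j^2)=h-1$. Hence
\begin{equation}\label{eq:radial}
v_p(u_i+u_j)=h-1\ \text{ if }u_i\equiv-u_j,\qquad v_p(u_i+u_j)=0\ \text{ otherwise,}
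\end{equation}
and these numbers are even. The colour is therefore the cut of the triangle $I\setminus\{i\}$ given by the signs of the $u_j$. As for outer edges, the colour and $a$ determine the projection of $\xi$ at $p$ to the quotient $\bF_2^3/\langle(1,1,1)\rangle$ of $\Lambda$ belonging to this triangle. The four cuts of the triangle are distinct in that quotient.

This defines a descent datum, for which $\xi$ is admissible whatever the signs of the $u_i$.

\emph{Masses.} Each $A_e$ lies in a coset of $V$. So an outer edge has mass at most $\#A_e/\#V\le1$. The same holds for a radial edge, after projecting to its triangle. It remains to show that the inner edges have total mass less than $6$.

If no inner edge is mixed, take a nonzero element of $V$. It has different coordinates at two adjacent edges $ik$ and $jk$, so $ij$ has mass at most $1/2$. In general the mass of $ij$ is at most $2^{-\varrho}\,\#A_{ij}$, where $\varrho$ counts the $k\in I\setminus\{i,j\}$ for which $ik$ or $jk$ is mixed. If just one inner edge is mixed, the total is at most $2+4\cdot\frac12+1=5$. If just two opposite ones are mixed, it is at most $2\cdot2+4\cdot\frac14=5$. If all are mixed, it is at most $3$. In the remaining cases every mixed inner edge is adjacent to another one, so all masses are at most $1$, and some unmixed inner edge has mass at most $1/2$. Thus the datum is subcritical.

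\emph{Uniform classes.} After discarding, $\xi$ is uniform for every choice of signs. Write $\sigma_{ij}\bb_{ij}$ for the colour of the inner edge $ij$. Test \eqref{eq:inner} on $ij$, and look at the exponent of $a_j-a_k$. This gives $\sigma_{ik}+\sigma_{jk}=\sigma_{ij}$ in $\bF_2$, so $(\sigma_{ij})$ is a cut of $I$. Replacing $u_i$ by $-u_i$ changes the colours of exactly those inner edges that contain $i$. So we can choose the signs so that all $\sigma_{ij}$ vanish.

Now $\xi_{ik}/\xi_{jk}$ is a square on $a_i=a_j$. In case $(r)$, look at the exponent of $a_r-a_l$ for $l\notin\{i,j,r\}$. It shows that the colour of $rl$ has equal coordinates at $ik$ and $jk$. So the colour of an outer edge is constant on all inner edges, and the colour of a radial edge is constant on its triangle. A cut cannot contain a whole triangle, so all these colours are $0$.
\end{pro}

\subsection{The cross ratio}
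We choose the signs as in Proposition~\ref{prop:signs}. For $\{j,k,l\}=\{2,3,4\}$ put $\pi_j=(u_1+u_j)(u_k+u_l)$, and define $\lambda=\pi_3/\pi_2$. Since $\pi_2-\pi_3=(u_1-u_4)(u_3-u_2)$, we have
\begin{equation}\label{eq:lambda}
1-\lambda=\frac{\Delta_{14}\Delta_{32}\,\zeta^2}{\pi_2\,\pi_4}.
\end{equation}
The function $\lambda$ is not constant. Indeed $\lambda\ne1$, while $\lambda$ takes the value $1$ at a point above $R$ where all $u_i/u_1$ equal $1$. Such a point exists because the $x-a_i$ with $i\in I$ are independent modulo squares in $\bar\bQ(x)$.

We define exponents $\rho_e$ by $\Delta_{14}\Delta_{32}\,\delta^2=\pm\prod_e\ell_e^{\rho_e}$. Thus $\rho_e=1$ for the edges $14$ and $23$ and for the radial edges. We call these the \textbf{odd} edges. We have $\rho_e=2$ for the outer edges, and $\rho_e=0$ for all others.

\begin{prop}\label{prop:lambda}
The values of $\lambda$ and $1-\lambda$ at every place are divisible by $4$. After discarding, $\lambda=w^4$ for some $w\in M$, and
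\[
B:=[1-w^4]_4=\kappa_B\prod_e\ell_e(a)^{\rho_e},
\]
where $\kappa_B$ is a unit at all $p>P$ and lies in a finite set independent of $a$ and $s$.
\end{prop}
\begin{pro}
Let $v$ be a place, or $v=v_p$ with $p>P$. We claim that $v(\lambda)$ and $v(\pi_2\pi_4)$ are divisible by $4$. The claim is not affected by scaling the $u_i$.

In the situation of Section~\ref{sec:val}, the numbers \eqref{eq:vsum} have the same parity and one of them is $0$. So they are all even. Hence either they all vanish, or $h$ is even and they equal $h$ on a cut and $0$ elsewhere. A cut of $I$ meets the three perfect matchings in numbers of the same parity. So in the second case $v(\lambda)$ and $v(\pi_2\pi_4)$ are multiples of $2h$.

If $p$ lies on the radial edge $ri$, its colour is $0$. So the $u_j$ with $j\ne i$ are congruent units. By \eqref{eq:radial} the three numbers $v(\pi_j)$ are then equal and even. This proves the claim.

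By \eqref{eq:lambda} we get $v(1-\lambda)\equiv v(\Delta_{14}\Delta_{32}\delta^2)\pmod4$. This gives the assertions about places and about $[1-\lambda]_4$. Moreover $[\lambda]_4$ is represented by a unit at all $p>P$, so it lies in a fixed finite set. At a prime on the edge $14$ we have $v_p(\lambda)\equiv0$ and $v_p(1-\lambda)\equiv1$ modulo $4$, which forces $\lambda\equiv1\pmod p$. Testing on $14$ gives $[\lambda]_4=1$.
\end{pro}

\section{Proof of the main result}\label{sec:proof}

The descent data in this section depend on $\kappa_B$. We treat its finitely many values separately.

\subsection{Passing to a conic}
\begin{lem}\label{lem:conic}
After discarding, $2(1+w^2)$ is a square in $M$.
\end{lem}
\begin{pro}
For a valuation $v$ with $v(2)=0$, the number $v(1+w^2)$ is $0$, $2v(w)$ or $v(1-w^4)$. So $\gamma=[2(1+w^2)]_2$ is defined, and $v_p(\gamma)=0$ for $p>P$ unless $p$ lies on an odd edge. On an odd edge we have $w^2\equiv\pm1$. If $w^2\equiv1$, then $\gamma$ is a square at $p$. If $w^2\equiv-1$, then $p\equiv1\pmod4$, and $\gamma=B$ at $p$ modulo squares.

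For $\Lambda=\bF_2$ these are the colours $0$ and $1$. An odd edge has mass at most $\frac12+\frac14$, so the datum is subcritical, and we may assume that $\gamma$ is uniform. Testing the constant $-1$ shows that no edge has colour $1$. So $\gamma$ lies in a fixed finite set, and testing on $14$ gives $\gamma=1$.
\end{pro}

The conic $v^2=2(1+w^2)$ is parametrised birationally by
\[
w=\frac{t^2-2t-1}{t^2+2t-1},\qquad v=\frac{2(t^2+1)}{t^2+2t-1}.
\]
So we obtain a nonconstant $t\in M$ with
\begin{equation}\label{eq:t}
1-w^4=\frac{16\,t(t^2-1)(t^2+1)^2}{(t^2+2t-1)^4}.
\end{equation}
Write $t=t_1/t_0$ and $Q=t_0^2+t_1^2$. For $\tau$ in $W=\{\infty,0,1,-1\}$ let $F_\tau$ be the linear form $t_0$, $t_1$, $t_1-t_0$, $t_1+t_0$ respectively. By \eqref{eq:t},
\begin{equation}\label{eq:forms}
Q^2\prod_{\tau\in W}F_\tau=B\cdot(\text{a fourth power}).
\end{equation}
At a place, or at a prime $p>P$, we scale so that $\min(v(t_0),v(t_1))=0$. Then at most one of the five elements $Q$, $F_\tau$ is a non-unit. So at every place $v(Q)$ is even and each $v(F_\tau)$ is divisible by $4$.

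\begin{lem}\label{lem:Q}
After discarding, $v_p(Q)$ is even for all $p>P$.
\end{lem}
\begin{pro}
Put $\theta=[1+t^2]_2$. By \eqref{eq:forms}, $v_p(Q)$ can be odd only on an outer edge. In that case $t^2\equiv-1$. Hence $p\equiv1\pmod4$, and $B$ is a square at $p$ because $t(t^2-1)\equiv(1-t)^2$. The form $\ell_{14}$ occurs exactly once in the restriction of $B/\ell_e^2$ to the hyperplane of an outer edge $e$. So by Lemma~\ref{lem:test}~(1), $B$ is a square at $p$ with probability $\frac12+O(p^{-1/2})$. Thus the colour $1$ contributes at most $1/4$ to the mass.

If $p$ lies on an odd or an outer edge and $v_p(Q)$ is even, then some $F_\tau$ is a non-unit. So $\theta$ is $1$ or $2$ at $p$. These two classes agree for $p\equiv\pm1\pmod8$, so the colour $0$ contributes at most $3/4$.

Hence odd edges have mass at most $3/4$, and outer edges at most $1$. The datum is subcritical, and we may assume that $\theta$ is uniform. Testing the constant $-1$ shows that no edge has colour $1$.
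\end{pro}

\subsection{Reaching the fixed quartic}
For $\tau'\neq\tau$ let $F_{\tau'}(\tau)\in\bQ^\times$ be the value of $F_{\tau'}$ at $(t_0,t_1)=(1,\tau)$, or at $(0,1)$ if $\tau=\infty$.

\begin{prop}\label{prop:last}
After discarding, every section has a point $\tau\in W$ with the following property. The ratios of the three forms $F_{\tau'}/F_{\tau'}(\tau)$, for $\tau'\ne\tau$, are fourth powers in $M$.
\end{prop}
\begin{pro}
The Kummer classes modulo fourth powers of the ratios of the $F_\tau$ define
\[
\xi\in\bQ^\times\otimes\Lambda,\qquad\Lambda=(\bZ/4\bZ)^W/\langle(1,1,1,1)\rangle .
\]
The group $\bF_p^\times\otimes\Lambda$ is isomorphic to $\Lambda$ for $p\equiv1\pmod4$, and to $\Lambda/2\Lambda$ for $p\equiv3\pmod4$. Under this isomorphism $U$ is the image of $V$.

\emph{Local conditions.} By \eqref{eq:forms} and Lemma~\ref{lem:Q}, we have $v_p(\xi)=0$ unless $p$ lies on an edge $e$ with $\rho_e\ne0$. In that case $t\equiv\tau\pmod p$ for some $\tau\in W$, and the colour is $\rho_e\bb_\tau$. After scaling, $Q$ and the $F_{\tau'}$ with $\tau'\ne\tau$ are congruent to their values at $\tau$. Then \eqref{eq:forms} determines $F_\tau$ modulo fourth powers. So each $\Omega_{e,c}$ is a single element.

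\emph{Masses of odd edges.} Here $m_e(A,p)\le\#A_e/\#U$. If $\#A_e=1$, then $\#U\ge2$ for $p\equiv1\pmod4$. If $\#A_e=2$, then $V_e$ is a direct summand $\bZ/4\bZ$ of $\Lambda$. If $\#A_e\ge3$, then $V_e$ contains a direct summand $(\bZ/4\bZ)^2$. In all cases $m_e(A,p)$ is at most $1/2$ for $p\equiv1\pmod4$, and at most $1$ for $p\equiv3\pmod4$. So the mass is at most $3/4$.

\emph{Masses of outer edges.} Modulo squares at $p$, the triple $(t,t-1,t+1)$ equals
\[
(B,B,B),\qquad(-B,-1,1),\qquad(1,2B,2),\qquad(-1,-2,2B)
\]
for $\tau=\infty,0,1,-1$ respectively. The differences $2\bb_\tau-2\bb_{\tau'}$ form a Klein four group in $\Lambda$. Its nonzero elements correspond to the three partitions of $W$ into pairs. The triples of $\tau$ and $\tau'$ agree exactly if $2\bb_\tau-2\bb_{\tau'}$ lies in a subgroup $N=N(p,a)$, described by the following table. The last two columns give the probability of the condition, averaged over the two classes of $p$ modulo $8$. They hold up to $O(p^{-1/2})$, as in the proof of Lemma~\ref{lem:Q}.
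\[
\begin{array}{c|c|c|c}
\text{partition}&\text{lies in $N$ iff these are squares}&p\equiv1\ (4)&p\equiv3\ (4)\\ \hline
\{\infty,0\},\{1,-1\}&-1,\ B&1/2&0\\
\{\infty,1\},\{0,-1\}&2,\ B&1/4&1/4\\
\{\infty,-1\},\{0,1\}&2,\ -B&1/4&1/4
\end{array}
\]
Let $U_e\subseteq U$ be the image of $V_e$. It has order $\#V_e$ for $p\equiv1\pmod4$ and is trivial otherwise. All elements of a coset of $U_e$ agree modulo squares. So such a coset meets $\Omega_{e,c}$ for at most $\#(N\cap V_e)$ colours $c\in A_e$. Splitting a coset of $U$ into cosets of $U_e$, we find
\[
m_e(A,p)\le\bE_a\,\#(N\cap V_e)\big/\#U_e .
\]
For $V_e=0$ the mass is at most $1$. For $V_e$ of order $2$ it is at most $\frac12(\frac34+1)$ or $\frac12(\frac58+\frac54)$. For $V_e$ of order $4$ it is at most $\frac12(\frac12+\frac32)$. None of these exceeds $1$, and there are odd edges. So the datum is subcritical.

\emph{Uniform classes.} After discarding, $\xi$ is uniform. Each edge $e$ with $\rho_e\ne0$ then has a colour $\rho_e\bb_{\tau(e)}$. Put $\tau=\tau(14)$. Testing on $14$ shows that, for $\tau',\tau''\ne\tau$,
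\begin{equation}\label{eq:final}
\frac{\xi_{\tau'}/F_{\tau'}(\tau)}{\xi_{\tau''}/F_{\tau''}(\tau)}
\end{equation}
is a fourth power on $a_1=a_4$. An edge $f$ with $\rho_f\neq0$ and $\tau(f)\ne\tau$ contributes the factor $\ell_f^{\rho_f}$ to one of these monomials. Among the forms $\ell_f$ with $\rho_f\ne0$ and $f\ne14$, only those of the radial edges $r1$ and $r4$ become proportional on $a_1=a_4$. Hence $\tau(f)=\tau$ for all $f$ except possibly these two. In particular $\tau(23)=\tau$, and testing on $23$ gives $\tau(r1)=\tau(r4)=\tau$ as well.

So the monomials \eqref{eq:final} are constants, and hence fourth powers in $\bQ$. The proposition follows from Lemma~\ref{lem:kummer}.
\end{pro}

\subsection{Conclusion}
We discard so that Proposition~\ref{prop:last} applies to all sections of $X_a$. One of the three normalised forms in that proposition is the mean of the other two. For $\tau=\infty,0,1,-1$, and $t_0=1$, this is the identity
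\[
(t-1)+(t+1)=2t,\quad(1-t)+(1+t)=2,\quad1+t=2\cdot\tfrac{1+t}2,\quad1+(-t)=2\cdot\tfrac{1-t}2 .
\]
Dividing by that form, we obtain $\alpha,\beta\in M$ with $\alpha^4+\beta^4=2$. Here $\alpha^4$ is a M\"obius function of $t$ that takes the value $1$ at $\tau$. So $\alpha$ and $\beta$ are nonconstant, and by Proposition~\ref{prop:criterion} the section $s$ comes from a point $x_0\in X_a(\bQ)$.

It follows that $M$ has a place $v$ above $x_0$ with residue field $\bQ$. The curve \eqref{eq:quartic} has no rational point at infinity, so $\alpha$ takes the value $\pm1$ at $v$. Hence $t$ takes the value $\tau$, and $v(1-\lambda)>0$ by \eqref{eq:t}. In the notation of Section~\ref{sec:val} this forces $h>0$, because for $h=0$ all factors of \eqref{eq:lambda} are units. Before scaling we have $h=v(\zeta)-2\min v(u_i)$, and this is positive only above $R$. So $x_0=R$.

Thus every section comes from a Weierstrass point. Distinct rational points have non-conjugate sections, by Kummer theory on the Jacobian and the Mordell--Weil theorem. This proves part (1) of the Main Result.

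For part (2), let $X'\to X_a$ be nonconstant and let $s'$ be a section of $X'$. It induces a section $s$ of $X_a$, and the field of $s$ embeds into the field of $s'$. So the latter contains $\alpha$ and $\beta$, and Proposition~\ref{prop:criterion} applies to $s'$. \hfill$\square$

\subsection{Final remarks}\label{sec:final}
Theorem~\ref{thm:local} enters only in Section~\ref{sec:special} and through Theorem~\ref{thm:rankzero}. For sections that are known to come from points over all completions, the proof does not need it.

The argument uses that the discriminant of the family is a product of the linear forms $a_i-a_j$. It does not reach polynomials with generic Galois group, among which the split ones have density zero. It uses the ground field $\bQ$ through the finiteness of $X_0(32)(\bQ)$. Finally, it does not decide Conjecture~\ref{conj} for the curves in the exceptional set, which include all $X_a$ with a rational point that is not a Weierstrass point.

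\appendix
\section{Divisors in a dyadic interval}\label{app}

We write $\mathrm e(\vartheta)=e^{2\pi i\vartheta}$. The following lemma says that the Fourier transform of a localised divisor function hardly depends on where the divisor is localised.

\begin{lem}\label{lem:scale}
Let $Z\ge16$ and $Z\le Y,Y'\le N/Z$. For a residue class $b$ modulo $q$ put
\[
\Sigma_Y(\vartheta)=\sum_{\substack{Y\le d<2Y\\ d\equiv b\ (q)}}\ \sum_{1\le l\le N/d}\mathrm e(\vartheta dl).
\]
Then $\Sigma_Y(\vartheta)-\Sigma_{Y'}(\vartheta)\ll NZ^{-1/2}\log N$ for all $\vartheta\in\bR$, with an absolute implied constant.
\end{lem}
\begin{pro}
By Dirichlet's theorem, $\vartheta=u/r+\beta$ with $u$ prime to $r$, with $1\le r\le NZ^{-1/2}$ and $|\beta|\le Z^{1/2}/(rN)$. If $r>Z^{1/2}$, then \cite{Va} Lemma 2.2 gives
\[
\Sigma_Y(\vartheta)\ll\sum_{d\le2Y}\min\Big(\frac Nd,\frac1{\|\vartheta d\|}\Big)\ll\Big(\frac Nr+Y+r\Big)\log N\ll NZ^{-1/2}\log N,
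\]
and likewise for $Y'$.

Now let $r\le Z^{1/2}$. For $d<2Y$ we have $|\beta d|\le1/(2r)$. So if $r\nmid d$, then $\|\vartheta d\|\ge1/(2r)$ and the inner sum is $O(Z^{1/2})$. If $r\mid d$, then the inner sum is
\[
\frac1d\int_0^N\mathrm e(\beta t)\,dt+O(1+|\beta|N),
\]
with an error that is again $O(Z^{1/2})$. These errors add up to $O(YZ^{1/2})=O(NZ^{-1/2})$. The multiples of $r$ in the class $b$ modulo $q$ form a progression, possibly empty, of some density $\theta$. The sum of $1/d$ over its members in $[Y,2Y)$ is $\theta\log2+O(1/Y)$. Hence
\[
\Sigma_Y(\vartheta)=\theta\log2\int_0^N\mathrm e(\beta t)\,dt+O(NZ^{-1/2}),
\]
and the main term does not depend on $Y$.
\end{pro}

\end{document}
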